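\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\e}{\mathrm{e}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\title[Topological inflation]{Topological inflation and cosmic no-hair for the Einstein--Yang--Mills--Higgs system}
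\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the core of a sufficiently thick domain wall, string or monopole inflates forever, as predicted by Linde and Vilenkin in 1994. The result holds for the Einstein--Yang--Mills--Higgs system with any compact gauge group, without symmetry, under the condition $V''+\frac43V>0$ at the critical points of the Higgs potential. For positive potentials we also show that slowly varying expanding data have future geodesically complete developments, however far the Higgs field ranges. Every observer then approaches a de Sitter space, whose cosmological constant may depend on the observer. The proof uses a complete gauge fixing, the finiteness of conformal time, and a Gr\"onwall inequality for derivatives along an orthonormal frame.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

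The cosmic no-hair conjecture asserts that an expanding universe with positive vacuum energy comes to look like de Sitter space to each of its observers. Wald \cite{Wal83} proved this for a large class of homogeneous models, and Rendall \cite{Ren04} extended his argument to scalar fields with positive potentials. The theory without symmetry began with Friedrich, who used Penrose's conformal compactification to prove the stability of de Sitter space, first in vacuum \cite{Fri86} and then in the presence of Yang--Mills fields \cite{Fri91}. Ringstr\"om \cite{Rin08} treated scalar fields near a positive non-degenerate minimum of the potential, in arbitrary spatial topology, and Svedberg \cite{Sve11} added a Maxwell field. Later developments include power law inflation \cite{Rin09}, Yang--Mills fields in higher dimensions \cite{LOW22}, and expansions at the conformal boundary \cite{Lei26}. In each of these stability theorems the matter stays close to a single attracting homogeneous solution.

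When a symmetry is spontaneously broken this need not be possible. The Higgs field may wind around the set of vacua, and it is then forced to climb to the top of the potential along a wall, along a string or at a monopole. In 1994 Linde \cite{Lin94} and Vilenkin \cite{Vil94} argued that if such a defect is thicker than the Hubble radius, then its core expands exponentially and never stops doing so. This scenario, called \emph{topological inflation}, gives eternal inflation by a purely classical mechanism. It is supported by numerical studies in plane and spherical symmetry \cite{SSTM96,CV97}. As far as we know it has not been proved for the Einstein equations. The difficulty is that the core is modelled on an \emph{unstable} homogeneous solution. Neighbouring worldlines roll off the top of the potential at arbitrarily late times, so there is no background to which the solution remains close.

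Our method has features in common with that used by Taujanskas \cite{Tau19} for a charged scalar field on a fixed de Sitter space (see also \cite{NT25}). There a conformal rescaling turns the infinite future into a bounded interval of conformal time, the gauge is fixed completely so that every component of the potential can be estimated, and a Gr\"onwall inequality closes the estimates at all orders. Near a defect the first step cannot be taken literally, since the core and its surroundings expand at different rates and no function of time alone rescales both. Nevertheless, conformal time is finite along each worldline. We let an orthonormal frame carry the rescaling, point by point, and we fix the gauge completely for both the Levi-Civita and the Yang--Mills connections. Each derivative along the frame then comes with a damping factor, and enough derivatives overcome the instability.

The paper is arranged as follows. Section \ref{sec:results} summarizes the results, Sections \ref{sec:conv} and \ref{sec:system} fix the notation and the equations, and Section \ref{sec:main} contains the precise statements. The gauge is fixed in Section \ref{sec:gauge} and the local theory is discussed in Section \ref{sec:wp}. Sections \ref{sec:energies} and \ref{sec:estimates} construct and estimate the energies. The main theorems are proved in Sections \ref{sec:pfA}--\ref{sec:pfC}.

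\section{Results}\label{sec:results}

We consider expanding initial data which vary little over a fixed number of Hubble lengths. Over longer distances the Higgs field, its velocity and the shear may vary by any bounded amount. Our assumption on the potential is that
\begin{equation}\label{informal}
V''+\tfrac43V>0
\end{equation}
at its critical points, with a modification at low energies which permits vacua with $V\leq0$. Maxima, saddles and degenerate critical points are allowed. Informally, the results are as follows.

\begin{theorem}
If such data contain a topological defect, then their development contains a future complete timelike geodesic which remains in the core of the defect. On balls of exponentially growing radius around this geodesic the curvature converges to that of de Sitter space.
\end{theorem}

\begin{theorem}
If $V>0$ and the initial surface is closed, then the development of such data is future causally geodesically complete. Every observer approaches a de Sitter space whose cosmological constant is a critical value of $V$.
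\end{theorem}

\begin{corollary}
For $V=\frac\beta4(|\phi|^2-\eta^2)^2$ with $\eta^2>3$, there are non-empty open sets of data containing eternally inflating walls, strings and monopoles, both global and gauged.
\end{corollary}

In terms of the Planck mass $m_{\rm Pl}=G^{-1/2}$ the last condition reads $\eta>\sqrt{3/8\pi}\,m_{\rm Pl}\approx0.345\,m_{\rm Pl}$. The critical value found numerically in \cite{SSTM96} is about $0.33\,m_{\rm Pl}$, and a critical thickness for test defects on de Sitter space was found in \cite{BV94}. The constant $\frac43$ is optimal for our gradient estimate (Remark \ref{rem:sharp}). We make no claim about the fate of defects when \eqref{informal} fails, or about thin defects. If the vacuum energy is not positive, we follow each worldline only until its expansion rate drops to a prescribed positive level.

Several ingredients come from earlier work. Symmetric hyperbolic frame formulations of the type we use appear in \cite{ERW97,FS21}. Localization by cutting off the data is due to Ringstr\"om \cite{Rin08}. Combining a crude high order estimate with ODE estimates at low order is the strategy used for big bang singularities in \cite{FRS23}. The picture of independently evolving worldlines, and the Hamilton--Jacobi ansatz of Section \ref{sec:pfC}, are those of Salopek and Bond \cite{SB90}. The main new step is to give up comparison with a reference solution. We show instead that \emph{gradients} contract along every orbit of the homogeneous dynamics, including orbits which linger near unstable equilibria.

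\section{Conventions}\label{sec:conv}

The signature is $(-,+,+,+)$ and $8\pi G=1$. Greek indices are spacetime indices. The indices $a,b,c,d$ refer to a spatial orthonormal frame $e_a=e_a^i\partial_i$ and are summed when repeated. We put $R_{\alpha\beta\mu\nu}=g(R(e_\alpha,e_\beta)e_\mu,e_\nu)$, where $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. A bar marks objects intrinsic to a spacelike slice.

For an array of functions $u$, we write $\eth^ju$ for the array of all $e_{a_1}\cdots e_{a_j}u$. The symbol $u*u'$ denotes a bilinear expression with constant coefficients. A matrix is \emph{stable} if all its eigenvalues have negative real part. All data and solutions are smooth.

\section{The Einstein--Yang--Mills--Higgs System}\label{sec:system}

Let $\mathsf G$ be a compact Lie group, possibly trivial, with an invariant inner product on its Lie algebra $\mathfrak g$ and an orthogonal representation on $\R^m$. Let $V:\R^m\to\R$ be smooth and $\mathsf G$-invariant, with $V(\phi)\to+\infty$ as $|\phi|\to\infty$. Its gradient and Hessian are denoted by $V'$ and $V''$. Any cosmological constant is included in $V$.

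The unknowns are a Lorentzian metric $g$ in four dimensions, a connection $\D=\nabla+A$ with curvature $F$ on a principal $\mathsf G$-bundle, and a section $\phi$ of the associated vector bundle. They satisfy
\begin{equation}\label{EYMH}
\begin{split}
&\Ric_{\mu\nu}=\langle\D_\mu\phi,\D_\nu\phi\rangle+Vg_{\mu\nu}+\langle F_{\mu\alpha},F_\nu{}^\alpha\rangle-\tfrac14g_{\mu\nu}\langle F_{\alpha\beta},F^{\alpha\beta}\rangle,\\
&\D^\mu\D_\mu\phi=V'(\phi),\qquad \D^\mu F_{\mu\nu}=J(\phi,\D_\nu\phi),
\end{split}
\end{equation}
where $J$ is defined by $\langle J(\phi,\psi),\xi\rangle=\langle\xi\phi,\psi\rangle$ for $\xi\in\mathfrak g$.

On a spacelike hypersurface with metric $h$ and future unit normal $e_0$, set
\[
k_{ab}=g(\nabla_{e_a}e_0,e_b)=H\delta_{ab}+\sigma_{ab},\qquad \tr\sigma=0,
\]
\[
p=\D_0\phi,\qquad \psi_a=\D_a\phi,\qquad E_a=F_{0a},\qquad B_a=\tfrac12\epsilon_{abc}F_{bc},
\]
and
\[
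\varrho=\tfrac12|\sigma|^2+\tfrac12|p|^2+V(\phi).
\]
\emph{Initial data} on a three-manifold $\Sigma$ are fields $(h,k,A,E,\phi,p)$ satisfying the constraints
\begin{align}
3H^2&=\varrho+\tfrac12\big(|\psi|^2+|E|^2+|B|^2-\bar R\big),\label{ham}\\
\bar\nabla_bk_{ab}-3\bar\nabla_aH&=\langle p,\psi_a\rangle+\epsilon_{abc}\langle E_b,B_c\rangle,\label{mom}\\
\bar\D_aE_a&=-J(\phi,p).\label{gauss}
\end{align}
For $x\in\Sigma$ let $\gamma_x(t)$ be the future unit speed normal geodesic through $x$ in the maximal globally hyperbolic development. We say that \emph{Gaussian coordinates are regular} at $(t,x)$ if $(t,x)\mapsto\gamma_x(t)$ is defined and is a local diffeomorphism there. The metric then pulls back to $-\d t^2+h_t$, and the quantities above refer to the level sets of $t$.

\section{Main Theorems}\label{sec:main}

\begin{definition}
Let $0<\lambda_0<\lambda_1$. The potential is \emph{admissible} for $(\lambda_0,\lambda_1)$ if the matrix
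\begin{equation}\label{adm}
V''+\tfrac43\max\{V,\lambda_0\}\,\mathrm{Id}
\end{equation}
is positive definite at every critical point of $V$ in $\{V\leq\lambda_1\}$.
\end{definition}

Local minima always satisfy this condition.

\begin{definition}
Given $N_1$ and $R_1$, initial data are \emph{$\eps$-homogeneous at $x$} if there is a chart centred at $x$ onto the ball of radius $R_1$ in $\R^3$, and a trivialization of the bundle over it, in which the components of
\[
h-\delta,\quad A,\quad E,\quad k-k(x),\quad \phi-\phi(x),\quad p-p(x)
\]
have $C^{N_1}$ norm less than $\eps$.
\end{definition}

\begin{theorem}[The Inflating Region]\label{thmA}
Let $V$ be admissible for $(\lambda_0,\lambda_1)$. There are positive constants $N_1,R_1,\kappa,C_1,\eps_0$ with the following property. Suppose that the data are $\eps$-homogeneous at $x$ with $\eps\leq\eps_0$, and that $H>0$ and $\lambda_0<3H^2\leq\lambda_1$ at $x$. Then Gaussian coordinates are regular along $\gamma_x$ up to and including the first time $T(x)$ at which $3H^2=\lambda_0$, and for all $t\geq0$ if there is no such time, in which case we put $T(x)=\infty$. Along $\gamma_x$, for $t<T(x)$, the following hold.
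\begin{enumerate}[(i)]
\item We have $|\sigma|\leq C_1\e^{-\kappa t}$ and
\[
|E|+|B|+|\bar\D\phi|+|\bar\D p|+|\bar\nabla k|+|\overline{\Ric}|\leq C_1\eps\e^{-\kappa t}.
\]
\item The function $\Theta=3H^2+C_1\eps\e^{-\kappa t}$ is non-increasing, and $V(\phi)\leq\Theta$.
\item If $T(x)=\infty$, then $3H^2$ converges to a critical value $\Lambda_\infty(x)\geq\lambda_0$ of $V$. For large $t$, Gaussian coordinates are regular on the $h_t$-ball of radius $\e^{\kappa t/2}$ about $x$. Uniformly on these balls, as $t\to\infty$,
\[
V(\phi)\to\Lambda_\infty(x),\qquad V'(\phi)\to0,\qquad p\to0,
\]
and the components of the Riemann tensor of $g$ in an orthonormal frame with $e_0=\partial_t$ converge to those of de Sitter space with cosmological constant $\Lambda_\infty(x)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Cosmic No-Hair]\label{thmB}
Let $V>0$ satisfy \eqref{informal} at its critical points in $\{V\leq\lambda_1\}$. There are $N_1,R_1$ and $\eps>0$ such that the following holds. If $\Sigma$ is closed and the data are $\eps$-homogeneous with $H>0$ and $3H^2\leq\lambda_1$ at every point, then the future of $\Sigma$ in the maximal development is $([0,\infty)\times\Sigma,-\d t^2+h_t)$, and it is future causally geodesically complete. Every future inextendible causal curve has a spatial limit $x\in\Sigma$, and the limits in Theorem \ref{thmA}(iii) hold along it.
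\end{theorem}

\begin{corollary}\label{cor}
Let $V$ be as in Theorem \ref{thmB} and let $\phi_*$ be any critical point with $V(\phi_*)<\lambda_1$, for instance a local maximum. All sufficiently small perturbations of de Sitter space with $\phi\equiv\phi_*$ and $A=0$ are future causally geodesically complete.
\end{corollary}

\begin{theorem}[Topological Inflation]\label{thmC}
Suppose that the hypotheses of Theorem \ref{thmA} hold at every point of an embedded closed disc $\B\subset\Sigma$ of dimension one, two or three. Let $\lambda>\lambda_0+C_1\eps$, and assume that
\begin{enumerate}[(a)]
\item $3H^2+C_1\eps<\lambda$ on $\partial\B$;
\item in a trivialization over $\B$, the map $\phi|_{\partial\B}$ has no continuous extension $\B\to\{V<\lambda\}$.
\end{enumerate}
Then there is a point $x\in\B$ with $T(x)=\infty$ and $\Lambda_\infty(x)\geq\lambda$.
\end{theorem}

\begin{theorem}[Walls, Strings and Monopoles]\label{thmD}
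Let $m\in\{1,2,3\}$ and
\begin{equation}\label{quartic}
V=\Lambda+\tfrac\beta4(|\phi|^2-\eta^2)^2,\qquad \Lambda\geq0,\quad\beta,\eta>0,\quad \beta\eta^2<\tfrac43V(0).
\end{equation}
For every $\mathsf G$ there is a non-empty $C^{N_1}$-open set of initial data on $\mathbb S^3$ to which Theorem \ref{thmC} applies with $\lambda=V(0)$ and $\dim\B=m$. For all these data there is a point $x$ with $T(x)=\infty$ and $\Lambda_\infty(x)=V(0)$, and $\phi\to0$ uniformly on the balls of radius $\e^{\kappa t/2}$ about $x$. If $\Lambda>0$, the developments are future causally geodesically complete, and $\Lambda_\infty$ takes both values $\Lambda$ and $V(0)$.
\end{theorem}

For $\Lambda=0$ the last inequality in \eqref{quartic} is $\eta^2>3$.

\section{Field Equations and Gauge Fixing}\label{sec:gauge}

\subsection{Temporal Gauge for Both Connections}

In Gaussian coordinates put $e_0=\partial_t$. Choose an orthonormal frame and a trivialization of the bundle at $t=0$, and extend both by parallel transport along $e_0$, so that
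\[
\nabla_{e_0}e_a=0,\qquad A(e_0)=0.
\]
No freedom remains once the initial choices are made. Set $A_a=A(e_a)$ and $n_{ab}=\frac12\epsilon_{bcd}\,g(\nabla_{e_a}e_c,e_d)$. We divide the unknowns into those which may be large and those which will be small:
\[
y=(\phi,p,\sigma,H),\qquad w=(n,\psi,A,E,B),\qquad \Psi=(y,w).
\]

\begin{lemma}\label{lem:eqs}
In this gauge a solution of \eqref{EYMH} satisfies
\begin{equation}\label{frame}
\partial_te_a^i=-k_{ab}e_b^i
\end{equation}
and
\begin{equation}\label{full}
\begin{aligned}
\partial_t\phi&=p,\\
\partial_tp-e_a\psi_a&=-3Hp-V'(\phi)+w*w,\\
\partial_t\psi_a-e_ap&=-H\psi_a+E_a\phi+A_ap+\sigma*\psi,\\
\partial_tA_a&=-HA_a+E_a+\sigma*A,\\
\partial_tE_a+\epsilon_{abc}e_bB_c&=-2HE_a-J(\phi,\psi_a)+\sigma*E+w*w,\\
\partial_tB_a-\epsilon_{abc}e_bE_c&=-2HB_a+\sigma*B+w*w,\\
\partial_tk_{ab}+\epsilon_{acd}e_cn_{db}&=-3H\sigma_{ab}-\tfrac12(|\sigma|^2+|p|^2)\delta_{ab}+w*w,\\
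\partial_tn_{ab}-\epsilon_{acd}e_ck_{db}&=-Hn_{ab}+\sigma*n+p*\psi+w*w.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The connection is torsion free, so $[e_0,e_a]=-k_{ab}e_b$. This is \eqref{frame}, and it also gives $E_a=\partial_tA_a+k_{ab}A_b$. Differentiating $\psi_a=e_a\phi+A_a\phi$ in $t$ gives the equation for $\psi$. The equations for $p$, $E$ and $B$ are the frame components of the Higgs equation, the Yang--Mills equation and the Bianchi identity.

For $k$, start from $\Ric_{ab}=\partial_tk_{ab}+3Hk_{ab}+\overline{\Ric}_{ab}$. By \eqref{EYMH} the left-hand side is $V\delta_{ab}+w*w$. By \eqref{ham},
\[
V=3H^2-\tfrac12(|\sigma|^2+|p|^2)+\tfrac12\bar R+w*w.
\]
Substituting this, we obtain the stated equation, because in three dimensions
\[
\overline{\Ric}_{ab}-\tfrac12\bar R\delta_{ab}=\tfrac14\epsilon_{aa'a''}\epsilon_{bb'b''}\bar R_{a'a''b'b''}=\epsilon_{acd}e_cn_{db}+n*n.
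\]

For $n$, put $S_{ab}=\epsilon_{acd}\bar\nabla_ck_{db}=\epsilon_{acd}e_ck_{db}+\sigma*n$. The connection forms vanish on $e_0$, so the second structure equation and the Codazzi equation give
\[
\partial_tn_{ab}+k_{ac}n_{cb}=\tfrac12\epsilon_{bcd}R_{0acd}=\tfrac12\epsilon_{bcd}R_{cd0a}=S_{ba}.
\]
Finally $\epsilon_{cab}S_{ab}=\bar\nabla_bk_{cb}-3\bar\nabla_cH$. Hence $S_{ba}=S_{ab}+p*\psi+w*w$ by \eqref{mom}.
\end{proof}

\subsection{The Reduced System}

Fix an admissible potential. From now on $\sigma$ may be any trace-free $3\times3$ matrix, and we fix one choice of the bilinear expressions in \eqref{full}. For $0<\delta<\lambda_0/4$ define the compact set
\[
\K=\{y:\ H>0,\ \ \lambda_0-3\delta\leq3H^2\leq\lambda_1+3\delta,\ \ \varrho\leq3H^2+3\delta\}.
\]
On $\K$ we have $V\leq\lambda_1+6\delta$ and $4H^2\geq\frac43\max\{V,\lambda_0\}-4\delta$. By \eqref{adm} and compactness we can therefore fix $\delta$ so small that
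\begin{equation}\label{hess}
V''(\phi)+4H^2\,\mathrm{Id}>0\qquad\text{whenever }y\in\K\text{ and }V'(\phi)=0.
\end{equation}
Let $H_0>0$ and $H_1$ be given by $3H_0^2=\lambda_0-3\delta$ and $3H_1^2=\lambda_1+3\delta$.

To keep the expansion rate from falling too far, we modify one term. Let $\chi(H)\in[0,1]$ be smooth, equal to $1$ for $3H^2\geq\lambda_0-\delta$ and to $0$ for $3H^2\leq\lambda_0-2\delta$. In the equation for $k$, multiply the term $-\frac12(|\sigma|^2+|p|^2)\delta_{ab}$ by $\chi(H)$. We call the resulting equations, together with \eqref{frame}, the \emph{reduced system}, and we study it without imposing any constraints. It has the form
\begin{equation}\label{red}
\partial_t\Psi+M^ae_a\Psi=\big(f(y),\,\mathbf N(y)w\big)+w*w.
\end{equation}
Here $\mathbf N(y)$ is affine in $y$, and $f$ is the vector field of the ODE
\begin{equation}\label{ode}
\dot\phi=p,\qquad \dot p=-3Hp-V'(\phi),\qquad \dot\sigma=-3H\sigma,\qquad \dot H=-\tfrac12\chi(H)(|\sigma|^2+|p|^2).
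\end{equation}
The pair $(p,\psi)$ has the principal part of the wave equation, and the pairs $(E,B)$ and $(k_{\cdot b},n_{\cdot b})$ have that of Maxwell's equations. Using the entries of $k$ as coordinates in place of $(\sigma,H)$, we see that the matrices $M^a$ are constant and symmetric, with $|M^a\zeta_a|\leq|\zeta|$. The reduced system is thus symmetric hyperbolic. Any hypersurface which is spacelike for the metric with orthonormal frame $(\partial_t,e_a)$ is spacelike for the system.

\subsection{The Equation for Gradients}

Define $c$ by $[e_a,e_b]=c_{abd}e_d$. Without the constraints, $c$ need not be determined by $n$. We collect all the small quantities in
\[
Z=(\eth y,\ \eth w,\ w,\ c).
\]

\begin{lemma}\label{lem:Z}
Every solution of the reduced system satisfies
\begin{align}
\partial_ty&=f(y)+O(|Z|+|Z|^2),\label{yeq}\\
\partial_tZ+\mathbf M^ae_aZ&=\mathbf L(y)Z+Z*Z,\label{Zeq}
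\end{align}
where the $\mathbf M^a$ are constant symmetric matrices and $\mathbf L$ is smooth. The matrix $\mathbf L(y)$ is stable at every zero of $f$ in $\K$.
\end{lemma}

\begin{proof}
Equation \eqref{yeq} is part of \eqref{red}. Applying $e_b$ to \eqref{red} gives
\[
\partial_te_b\Psi+M^ae_ae_b\Psi=-k_{bd}e_d\Psi+\big(\d f(y)e_by,\ \mathbf N(y)e_bw\big)+Z*Z.
\]
In the equation for $w$ itself we regard $M^ae_a\Psi$ as an undifferentiated term, linear in $Z$. Differentiating the definition of $c$ in $t$ gives
\[
\partial_tc_{abd}=-Hc_{abd}+\sigma*c+e_bk_{ad}-e_ak_{bd}.
\]
These three equations make up \eqref{Zeq}.

The zeros of $f$ in $\K$ are the points with $p=0$, $\sigma=0$ and $V'(\phi)=0$. At such a point $\mathbf L$ is block triangular, and its diagonal blocks are copies of $\d f-H$, $\mathbf N-H$, $\mathbf N$ and $-H$.

The eigenvalues of $\d f$ are $0$, $-3H$, and the roots $\nu$ of $\nu^2+3H\nu+\omega=0$, where $\omega$ runs over the eigenvalues of $V''(\phi)$. Both roots have real part less than $H$ exactly when $4H^2+\omega>0$. So $\d f-H$ is stable by \eqref{hess}.

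The equation $\dot w=\mathbf Nw$ reads
\[
\dot n=-Hn,\quad \dot B=-2HB,\quad \dot A=-HA+E,\quad \dot\psi=-H\psi+E\phi,\quad \dot E=-2HE-J(\phi,\psi).
\]
The coupling between $\psi$ and $E$ is skew, by the definition of $J$. Hence $|\psi|^2+|E|^2$ decays exponentially, and then so do the other components. Thus $\mathbf N$ and $\mathbf N-H$ are stable.
\end{proof}

\section{Well-Posedness}\label{sec:wp}

We use two classical results.

\begin{theorem}[Choquet-Bruhat, Geroch \cite{CBG69,CB09}]\label{thm:CB}
Initial data for \eqref{EYMH} have a maximal globally hyperbolic development, unique up to isometry and gauge transformation. Solutions are locally unique, in the same sense, on each side of the initial surface. Every globally hyperbolic development of the data on an open subset of $\Sigma$ embeds in the maximal development. For closed $\Sigma$, Cauchy stability holds on compact time intervals.
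\end{theorem}

\begin{theorem}[see \cite{Maj84}]\label{thm:sh}
A quasilinear symmetric hyperbolic system with smooth coefficients and smooth data on a torus has a unique smooth solution for a short time. The solution extends for as long as it stays in a compact subset of the state space with bounded first spatial derivatives. Solutions are locally unique across spacelike hypersurfaces.
\end{theorem}

A solution $(e,\Psi)$ of the reduced system determines a metric $g$ with orthonormal frame $(\partial_t,e_a)$, a connection with $A(\partial_t)=0$ and $A(e_a)=A_a$, and a field $\phi$. We call the solution \emph{geometric} on an open set if there these fields solve \eqref{EYMH}, the frame is parallel along $\partial_t$, and all the components of $\Psi$ agree with their geometric definitions.

\begin{lemma}\label{lem:prop}
Let $(e,\Psi)$ solve the reduced system on $[0,\infty)\times\T$, where $\T$ is a three-torus. Let $\U$ be a relatively open subset on which $3H^2>\lambda_0-\delta$. Suppose that there is a smooth function $\vartheta:\U\to\R$ with compact sublevel sets whose derivative along every future causal vector is positive. If the values of $(e,\Psi)$ on $\U_0=\U\cap\{t=0\}$ come from initial data for \eqref{EYMH}, then the solution is geometric on $\U$, and $\U$ is a globally hyperbolic future development of $\U_0$.
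\end{lemma}

\begin{proof}
Let $\mathcal F\subset\U$ be the complement of the largest open set on which the solution is geometric. A development of the data on $\U_0$, put into our gauge, solves the reduced system near $\U_0$, since $\chi=1$ there. By uniqueness, $\mathcal F$ does not meet $\U_0$.

Suppose that $\mathcal F\neq\emptyset$. Then $\vartheta$ attains its minimum over $\mathcal F$ at a point $q$ with $t>0$. The level set $S$ of $\vartheta$ through $q$ is spacelike, and the solution is geometric on its past side. By continuity, the fields induced on $S$ near $q$ satisfy the constraints. Theorem \ref{thm:CB} gives a solution of \eqref{EYMH} in a full neighbourhood of $q$, which we identify with ours on the past side of $S$. Continue the $t$-lines across $S$ as geodesics, and continue the frame and the trivialization by parallel transport. By Lemma \ref{lem:eqs} this produces a geometric solution of the reduced system near $q$ which agrees with $(e,\Psi)$ to the past of $S$. By Theorem \ref{thm:sh} the two agree near $q$. This contradicts $q\in\mathcal F$.

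Finally, a past inextendible causal curve in $\U$ stays in a compact sublevel set of $\vartheta$, and $t$ decreases along it. It therefore has an endpoint in $\U$, which must lie on $\U_0$.
\end{proof}

\section{Pointwise and Sobolev Energies}\label{sec:energies}

\subsection{The Homogeneous Dynamics}

Along solutions of \eqref{ode} in $\K$,
\begin{equation}\label{mono}
\dot H\leq0,\qquad \dot\varrho=-3H(|\sigma|^2+|p|^2),\qquad \frac{\d}{\d t}(\varrho-3H^2)=-3H(1-\chi)(|\sigma|^2+|p|^2)\leq0.
\end{equation}
Moreover,
\[
\frac{\d}{\d t}\langle p,V'\rangle=V''(p,p)-3H\langle p,V'\rangle-|V'|^2\leq C|p|^2-\tfrac12|V'|^2.
\]
Since $|f|^2\leq C(|\sigma|^2+|p|^2+|V'|^2)$ on $\K$, we can choose first $\alpha>0$ small and then $C'$ large so that $\mathcal L=C'(\varrho+\alpha\langle p,V'\rangle)$ satisfies
\begin{equation}\label{lyap}
\partial_f\mathcal L\leq-|f|^2\qquad\text{on }\K.
\end{equation}
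Here $\partial_f$ is the derivative along $f$.

\subsection{The Pointwise Energy}

The next lemma upgrades stability at the equilibria to contraction along all orbits. The form $P$ is a contraction metric in the sense of \cite{LS98}, for the linear system $\dot Z=\mathbf L(y)Z$.

\begin{lemma}\label{lem:P}
There are a constant $\kappa\in(0,H_0/2]$ and a smooth positive definite symmetric matrix $P(y)$, defined near $\K$, such that
\[
P\mathbf L+\mathbf L^{\mathsf T}P+\partial_fP\leq-4\kappa P\qquad\text{on }\K.
\]
\end{lemma}

\begin{proof}
At each zero $y_*\in\K$ of $f$, Lemma \ref{lem:Z} gives a constant matrix $P_*>0$ with $P_*\mathbf L+\mathbf L^{\mathsf T}P_*<0$ at $y_*$, and hence near $y_*$. Glue finitely many of these with a partition of unity, using the identity matrix away from the zeros of $f$. The result is a smooth $P_0>0$ such that
\[
Q=P_0\mathbf L+\mathbf L^{\mathsf T}P_0+\partial_fP_0
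\]
is negative definite on $\K\cap\{f=0\}$. By compactness, $Q\leq-4\kappa P_0$ on a neighbourhood of this set, for some $\kappa\in(0,H_0/2]$. On the rest of $\K$ the function $|f|$ is bounded below. So $Q\leq(-4\kappa+C|f|^2)P_0$ on all of $\K$ for some $C$. By \eqref{lyap}, $P=\e^{C\mathcal L}P_0$ has the required property.
\end{proof}

\subsection{The Sobolev Energy}

Consider a solution on the torus $\T=\R^3/(5R\,\mathbb Z)^3$, and write $e$ for the matrix $(e_a^i)$. Let $\mu=\mu_t$ be the Riemannian volume $(\det e)^{-1}\d x$, normalized to be a probability measure. Then
\begin{equation}\label{measure}
\partial_t\mu=3\Big(H-\int H\,\d\mu\Big)\mu,\qquad \operatorname{div}_\mu e_a=-c_{abb}.
\end{equation}
Unless otherwise indicated, $L^q$ norms are taken with respect to $\mu$. For an integer $N$ to be chosen, we set
\[
X(t)=\|\eth^NZ\|_{L^2}.
\]

\section{Energy Estimates}\label{sec:estimates}

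In this section $C_*$ denotes constants which depend only on the reduced system, $\K$ and $\kappa$. In particular they do not depend on $N$ or on the size $R$ of the torus. Constants denoted by $C$ may also depend on $N$ and $R$, but not on the parameters $\Gamma$ and $\eps$.

\begin{proposition}\label{prop:global}
There is an integer $N$ such that for every $R$ there are $\Gamma,\eps_1>0$ with the following property. Suppose that $\eps\leq\eps_1$ and that, at $t=0$ on $\T$, we have $H>0$ and
\[
|e-\mathrm{Id}|\leq\tfrac12,\qquad \lambda_0-\delta\leq3H^2\leq\lambda_1+\delta,\qquad \varrho\leq3H^2+\delta,\qquad |Z|+|\eth^NZ|\leq\eps.
\]
Then the solution of the reduced system exists for all $t\geq0$, and
\begin{gather}
y\in\K,\qquad |Z|\leq b(t):=\Gamma\eps\e^{-\kappa t},\label{boot}\\
|\sigma|\leq C_*\e^{-\kappa t},\qquad |e|\leq C_*\e^{-H_0t},\qquad |e^{-1}|\leq C_*\e^{H_1t}.\label{framebd}
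\end{gather}
\end{proposition}

We prove this by a continuity argument. Assume that \eqref{boot} holds on an interval $[0,t_*)$, where $\Gamma\geq2$ and
\begin{equation}\label{small}
(\Gamma\eps)^{N+1}\leq\eps\leq1.
\end{equation}
In particular $b\leq\e^{-\kappa t}$.

\subsection{Zeroth Order Estimates}

By \eqref{yeq}, $\partial_t\sigma=-3H\sigma+O(b)$, which gives the bound for $\sigma$ in \eqref{framebd}. Thus $\int_0^{t_*}|\sigma|\,\d t\leq C_*$, and the bounds for $e$ and $e^{-1}$ follow from $\partial_te=-(H+\sigma)e$. Since $\partial_t\log\det e=-3H$, we also have
\begin{equation}\label{dx}
\d x\leq C\e^{3H_1t}\,\d\mu.
\end{equation}
By \eqref{yeq} and \eqref{mono}, the functions $3H^2$ and $\varrho-3H^2$ increase by at most $C\int b\,\d t\leq C\Gamma\eps$. Where $3H^2\leq\lambda_0-2\delta$ we have $\chi=0$, and so $|\partial_tH|\leq Cb$. Therefore
\begin{equation}\label{impK}
\lambda_0-2\delta-C\Gamma\eps\leq3H^2\leq\lambda_1+\delta+C\Gamma\eps,\qquad \varrho\leq3H^2+\delta+C\Gamma\eps.
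\end{equation}

\subsection{Higher Order Estimates}

\begin{lemma}\label{lem:high}
If $N$ is large enough, depending only on the reduced system, $\K$ and $\kappa$, then on $[0,t_*)$
\[
\|\eth Z\|_{L^\infty}\leq C\,\Gamma^{1-1/N}\eps\,\e^{-\kappa t}.
\]
\end{lemma}

\begin{proof}
Apply $e_I=e_{a_1}\cdots e_{a_N}$ to \eqref{Zeq}. Using $[\partial_t,e_a]=-He_a-\sigma_{ab}e_b$ and $[e_a,e_b]=c_{abd}e_d$, we obtain
\begin{equation}\label{commuted}
\partial_te_IZ+\mathbf M^ae_ae_IZ=\big(\mathbf L(y)-NH\big)e_IZ+\sigma*\eth^NZ+\mathcal R_I.
\end{equation}
Since $\eth y$ and $c$ are components of $Z$, the remainder $\mathcal R_I$ is a finite sum of products
\[
\Phi(y)\,\eth^{j_1}Z\cdots\eth^{j_r}Z
\]
with $\Phi$ smooth. Put $j=j_1+\dots+j_r$. The products are of two kinds.
\begin{enumerate}[(a)]
\item $r=2$ and $j=N$. These come from $Z*Z$ and from commuting $e_I$ with $e_a$.
\item $2\leq r\leq N+1$ and $j=N+1-r$. These arise when derivatives fall on $\mathbf L(y)$, or on the coefficient $k$ in $[\partial_t,e_a]$.
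\end{enumerate}
Let $Y=X+b^{N+1}$. By \eqref{measure} and \eqref{boot}, Lemma \ref{lem:interp} applies and gives
\begin{equation}\label{GN}
\|\eth^iZ\|_{L^{2N/i}}\leq Cb^{1-i/N}Y^{i/N},\qquad0\leq i\leq N.
\end{equation}
By H\"older's inequality, each product has $L^2$ norm at most $Cb^{r-j/N}Y^{j/N}$. In case (a) this is $CbY$. In case (b) it is $C(b^{N+1})^\theta Y^{1-\theta}$ with $\theta=(r-1)/N\in(0,1]$. Young's inequality therefore yields
\[
\Big(\sum_I\|\mathcal R_I\|_{L^2}^2\Big)^{1/2}\leq(1+Cb)X+Cb^{N+1}.
\]

Multiply \eqref{commuted} by $e_IZ$, sum over $I$ and integrate against $\mu$. The matrices $\mathbf M^a$ are constant and symmetric, so by \eqref{measure} their contribution is at most $CbX^2$. The terms involving $\mathbf L(y)$ and $\partial_t\mu$ contribute at most $C_*X^2$, and the term involving $\sigma$ at most $C\e^{-\kappa t}X^2$. Hence
\begin{equation}\label{gron}
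\frac{\d X}{\d t}\leq\big(-NH_0+C_*+C\e^{-\kappa t}\big)X+Cb^{N+1}.
\end{equation}
The instability of the homogeneous dynamics is contained in $C_*$, which does not depend on $N$. As $\kappa\leq H_0/2$, we can fix $N\geq4$ with
\[
NH_0-C_*\geq(N+1)\kappa+1\qquad\text{and}\qquad N\kappa\geq6H_1.
\]
Gr\"onwall's inequality and \eqref{small} then give $Y\leq C\eps\e^{-(N+1)\kappa t}$. Inserting this in \eqref{GN} with $i=1,2$, we find
\[
\|\eth Z\|_{L^N}+\|\eth^2Z\|_{L^N}\leq C\,\Gamma^{1-1/N}\eps\,\e^{-2\kappa t}.
\]

It remains to pass to $L^\infty$. In the fixed coordinates on $\T$ we have the Gagliardo--Nirenberg inequality
\[
\|u\|_{L^\infty}\leq C\|u\|_{L^N(\d x)}^{1-3/N}\|u\|_{W^{1,N}(\d x)}^{3/N}.
\]
By \eqref{dx}, replacing $\d x$ by $\mu$ costs a factor $C\e^{3H_1t/N}$. By \eqref{framebd}, replacing $\partial u$ by $\eth u$ costs another such factor. Thus
\[
\|u\|_{L^\infty}\leq C\e^{6H_1t/N}\big(\|u\|_{L^N}+\|\eth u\|_{L^N}\big).
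\]
Take $u=\eth Z$ and use $6H_1/N\leq\kappa$.
\end{proof}

\subsection{First Order Estimates}

Fix a point of $\T$ and let $W=\langle P(y)Z,Z\rangle^{1/2}$, which is comparable to $|Z|$. We regard \eqref{Zeq} as an ODE at this point, with $\mathbf M^ae_aZ$ as a source. By \eqref{yeq} and Lemma \ref{lem:P},
\[
\partial_tW\leq-2\kappa W+C\big(b^2+|\eth Z|\big).
\]
Integrating and using Lemma \ref{lem:high}, we get
\begin{equation}\label{impZ}
|Z|\leq C\big(1+\Gamma^{1-1/N}+\Gamma^2\eps\big)\,\eps\,\e^{-\kappa t}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Choose $\Gamma$ so large that $C(2+\Gamma^{1-1/N})\leq\Gamma/2$, where $C$ is the constant in \eqref{impZ}. Then choose $\eps_1$ so small that \eqref{small} holds, $\Gamma^2\eps_1\leq1$, and $C\Gamma\eps_1\leq\delta/2$ in \eqref{impK}. We conclude that $|Z|\leq b/2$ and that $y$ stays in a fixed compact subset of the interior of $\K$. So \eqref{boot} holds throughout the interval of existence.

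On a bounded time interval, \eqref{boot} and \eqref{framebd} bound $\Psi$, $e$, $e^{-1}$ and $\partial_i\Psi$. Differentiating \eqref{frame} then bounds $\partial_ie$. By Theorem \ref{thm:sh} the solution is global.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:pfA}

\subsection{Localization}

Let $C_*$ be the constant in \eqref{framebd}. Causal curves have coordinate speed at most $C_*\e^{-H_0t}$. The function
\[
\tau(t)=\int_0^tC_*\e^{-H_0t'}\,\d t'
\]
thus plays the role of conformal time, and it is bounded independently of $R$. Set
\[
R=2+\tau(\infty),\qquad R_1=2R,\qquad N_1=N+2.
\]

Let the data be $\eps$-homogeneous at $x$. In the corresponding chart, whose coordinate we call $z$, construct a frame by the Gram--Schmidt process. At $x$, \eqref{ham} gives $\varrho\leq3H^2+C\eps$. Hence $y(x)$ lies in a fixed compact set, and $(e,\Psi)$ is within $C\eps$ of the constant $(\mathrm{Id},(y(x),0))$ in $C^{N+1}$. Multiply the difference by a fixed cut-off function which equals $1$ for $|z|\leq R$ and is supported in $|z|<2R$. This gives data for the reduced system on $\T$. For small $\eps$ they satisfy the hypotheses of Proposition \ref{prop:global}, with $C\eps$ in place of $\eps$. We obtain a global solution with $|Z|\leq C\eps\e^{-\kappa t}$, where now $C$ includes the factor $\Gamma$.

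A future causal vector is a positive multiple of $\partial_t+v^ae_a$ with $|v|\leq1$. By \eqref{yeq} and \eqref{mono},
\[
(\partial_t+v^ae_a)(3H^2)\leq C\eps\e^{-\kappa t}.
\]
So for $C_1$ large, $\Theta=3H^2+C_1\eps\e^{-\kappa t}$ is non-increasing along \emph{all} future causal curves. With $\langle z\rangle=(1+|z|^2)^{1/2}$, define
\[
\U=\{\Theta>\lambda_0-\delta/2\}\cap\{\tau(t)+\langle z\rangle<R\}
\]
and
\[
\vartheta=t+\frac1{\Theta-\lambda_0+\delta/2}+\frac1{R-\tau(t)-\langle z\rangle}.
\]
If $C_1\eps_0<\delta/2$, then $3H^2>\lambda_0-\delta$ on $\U$. The sublevel sets of $\vartheta$ are compact subsets of $\U$, and $(\partial_t+v^ae_a)\vartheta\geq1$. On $\U\cap\{t=0\}$ the data have not been altered. By Lemma \ref{lem:prop} the solution is geometric on $\U$, and by Theorem \ref{thm:CB} the region $\U$ embeds in the maximal development. The embedding takes the $t$-lines to the normal geodesics. Note that
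\begin{equation}\label{inU}
\{|z|\leq1,\ 3H^2>\lambda_0-\delta/2\}\subset\U.
\end{equation}
In particular $\U$ contains the line $z=0$ up to and including the time $T(x)$.

\subsection{Asymptotics}

On $\U$ we have
\[
\D_a\phi=\psi_a,\qquad \D_ap=e_ap+A_ap,\qquad \bar\nabla k=\eth k+\sigma*n,
\]
and $\overline{\Ric}$ is a linear expression in $\eth n$ plus $n*n$. All of these are $O(|Z|)$, which together with \eqref{framebd} proves (i). The constraint \eqref{ham} now gives
\begin{equation}\label{hamlate}
|3H^2-\varrho|\leq C\eps\e^{-\kappa t}\qquad\text{on }\U.
\end{equation}
Since $V\leq\varrho$, this completes the proof of (ii), provided that $C_1$ was chosen large enough.

Suppose that $T(x)=\infty$. Along $z=0$ the function $\Theta$ is monotone, so $3H^2$ has a limit $\Lambda_\infty(x)\geq\lambda_0$. By \eqref{yeq} and \eqref{lyap},
\[
\partial_t\mathcal L\leq-|f(y)|^2+C\eps\e^{-\kappa t},
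\]
and therefore $\int_0^\infty|f(y)|^2\,\d t<\infty$. As $y$ is Lipschitz in $t$, it follows that $f(y)\to0$. Hence $p$, $\sigma$ and $V'(\phi)$ tend to zero, and $V(\phi)\to\Lambda_\infty(x)$ by \eqref{hamlate}. Since $\phi$ is bounded, $\Lambda_\infty(x)$ is a critical value.

Consider the $h_t$-ball of radius $\e^{\kappa t/2}$ about $z=0$ in $\T$. Its coordinate radius is at most $C_*\e^{(\kappa/2-H_0)t}$, which tends to zero. On this ball $|y-y(t,0)|\leq C\eps\e^{-\kappa t/2}$, because $\eth y$ is a component of $Z$. By \eqref{inU} the ball lies in $\U$ for large $t$, and the limits just obtained hold uniformly on it.

Finally, $R_{0a0b}=\partial_tk_{ab}+k_{ac}k_{cb}$, and $\partial_tk=O(|f|+|Z|)\to0$. The other components of the Riemann tensor are given by the Gauss and Codazzi equations in terms of $k$, $\bar\nabla k$ and $\overline{\Ric}$. Since $k\to(\Lambda_\infty(x)/3)^{1/2}\,\mathrm{Id}$ and the last two tend to zero, the limit is the tensor of constant sectional curvature $\Lambda_\infty(x)/3$. This proves (iii). \hfill$\blacksquare$

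\section{Proof of Theorem \ref{thmB}}\label{sec:pfB}

Choose $0<\lambda_0<\min\{\lambda_1,\min V\}$. Then $V$ is admissible for $(\lambda_0,\lambda_1)$. For small $\eps$, \eqref{ham} shows that $3H^2>\lambda_0$ initially, so Theorem \ref{thmA} applies at every point of $\Sigma$. By part (ii),
\[
3H^2\geq\min V-C_1\eps
\]
for $t<T(x)$, and the right-hand side exceeds $\lambda_0$ if $\eps$ is small. Hence $T\equiv\infty$. Pulling back by $(t,x)\mapsto\gamma_x(t)$ gives a solution on $[0,\infty)\times\Sigma$ with metric $-\d t^2+h_t$. It is globally hyperbolic because $\Sigma$ is compact.

By Theorem \ref{thmA}(i) there is a time $t_1$ after which $k\geq\frac12H_0h_t$. Along a causal geodesic with affine parameter $s$ and spatial velocity $u$,
\[
\frac{\d^2t}{\d s^2}=-k(u,u)\leq0\qquad\text{for }t\geq t_1.
\]
Thus $\d t/\d s$ is bounded to the future. Since $t\to\infty$ along any future inextendible causal curve, the geodesic is future complete. In particular the development has no extension to the future, so it is the whole future of $\Sigma$ in the maximal development.

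For $t'\geq t\geq t_1$ we have $h_{t'}\geq\e^{H_0(t'-t)}h_t$. The part of a causal curve after time $t$ therefore projects to a curve in $\Sigma$ of $h_t$-length at most $2/H_0$. So the projection has a limit $x$, and for large $t$ the curve lies in the ball of radius $\e^{\kappa t/2}$ about $x$. Theorem \ref{thmA}(iii) gives the last assertion. \hfill$\blacksquare$

\begin{proof}[Proof of Corollary \ref{cor}]
In the closed slicing of de Sitter space the slices are round spheres whose radius tends to infinity, and $3H^2\to V(\phi_*)$. A sufficiently late slice therefore satisfies the hypotheses of Theorem \ref{thmB} with room to spare. By Cauchy stability, so does the corresponding slice of any sufficiently small perturbation.
\end{proof}

\section{Proofs of Theorems \ref{thmC} and \ref{thmD}}\label{sec:pfC}

\subsection{Topological Inflation}

The argument is a version of Wa\.zewski's retraction principle. Extend the trivialization over $\B$ by parallel transport along the normal geodesics. Then $\phi$ and $\Theta$ are continuous functions on the set $\{(t,x):x\in\B,\ 0\leq t<T(x)\}$, which is open in $[0,\infty)\times\B$. Put
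\[
I(x)=\{t\in[0,T(x)):\ \Theta(t,x)<\lambda\}.
\]
By Theorem \ref{thmA}(ii), $I(x)$ is an interval, and $V(\phi(t,x))<\lambda$ for $t\in I(x)$. By (a), $0\in I(x)$ for $x\in\partial\B$.

Suppose that the conclusion of Theorem \ref{thmC} fails. Then every $I(x)$ is non-empty. Indeed, if $T(x)<\infty$, then $\Theta\leq\lambda_0+C_1\eps<\lambda$ at time $T(x)$, and hence $\Theta<\lambda$ shortly before. If $T(x)=\infty$, then $\Theta\to\Lambda_\infty(x)<\lambda$.

For each $x\in\B$ choose $t_x\in I(x)$ and a neighbourhood $O_x$ such that $t_x\in I(x')$ for all $x'\in O_x$. For $x\in\partial\B$ we take $t_x=0$, and for interior $x$ we take $O_x$ disjoint from $\partial\B$. Since the sets $I(x)$ are convex, a partition of unity yields a continuous function $\hat t$ on $\B$ with $\hat t(x)\in I(x)$ and $\hat t=0$ on $\partial\B$. Then $x\mapsto\phi(\hat t(x),x)$ is a continuous extension of $\phi|_{\partial\B}$ with values in $\{V<\lambda\}$. This contradicts (b), and Theorem \ref{thmC} is proved. \hfill$\blacksquare$

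\subsection{Initial Data Containing Defects}

Let $V$ be as in \eqref{quartic}. Its critical points are the origin, where $V''=-\beta\eta^2\,\mathrm{Id}$, and the minima $|\phi|=\eta$. Hence $V$ is admissible for all $0<\lambda_0<\lambda_1$. Let $H_*>0$ satisfy $3H_*^2=V(0)$.

Write $V(\phi)=v(|\phi|)$ with $v$ even, and consider the planar system
\[
\dot s=q,\qquad \dot q=-3\mathcal Hq-v'(s),\qquad \mathcal H=\big(\tfrac16q^2+\tfrac13v(s)\big)^{1/2}.
\]
The origin is a saddle. Its unstable manifold is locally the graph of a smooth odd function $q(s)$, whose slope $\nu=q'(0)$ is the positive root of
\begin{equation}\label{nu}
\nu^2+3H_*\nu=\beta\eta^2.
\end{equation}
On this graph $\mathcal H$ is a smooth even function of $s$. The identity $\dot{\mathcal H}=-\frac12q^2$ shows that $q=-2\,\d\mathcal H/\d s$. We may therefore regard $\mathcal H$ as a smooth radial function on a ball $\{|\phi|\leq a\}\subset\R^m$, with $0<a<1$. It is strictly decreasing in $|\phi|$, and
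\begin{equation}\label{HJ}
3\mathcal H^2=V+2|\mathcal H'|^2,\qquad \mathcal H(0)=H_*.
\end{equation}

On $\mathbb S^3\subset\R^4$ put $\phi=a(x^1,\dots,x^m)$. We claim that there is a metric $h_0$ with $\bar R(h_0)=|\d\phi|^2_{h_0}$. Consider the lowest eigenvalue of
\[
-8\Delta_h+\bar R(h)-|\d\phi|_h^2.
\]
It is positive for the unit round metric, since $ma^2<6$. It is negative for a Berger metric of negative scalar curvature. So it vanishes for some metric $h$ on a path between the two. If $u>0$ is a corresponding eigenfunction, then $h_0=u^4h$ has the required property.

For $L>0$ define, on the trivial bundle,
\begin{equation}\label{data}
h=L^2h_0,\qquad k=\mathcal H(\phi)h,\qquad p=-2\mathcal H'(\phi),\qquad A=E=0.
\end{equation}
The relation $\bar R=|\d\phi|^2$ is scale invariant, so \eqref{ham} follows from \eqref{HJ}. Both sides of \eqref{mom} equal $-2\bar\nabla_a(\mathcal H(\phi))$. The constraint \eqref{gauss} holds because $p$ is parallel to $\phi$ and $\mathfrak g$ acts by skew matrices. Thus \eqref{data} are initial data for every $L$. In normal coordinates, for large $L$, they are $\eps$-homogeneous at every point with $\eps=C/L$.

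Let $\B$ be the $m$-dimensional hemisphere $\{x^4\geq0,\ x^i=0\text{ for }m<i\leq3\}$. Then $\phi$ maps $\partial\B$ homeomorphically onto the sphere $|\phi|=a$, so every continuous extension to $\B$ has a zero. This is condition (b) with $\lambda=V(0)$. On $\partial\B$, $3H^2$ equals a constant $\lambda_a<V(0)$, and $\lambda_a\leq3H^2\leq V(0)$ everywhere. Choose $\lambda_1>V(0)$ and $0<\lambda_0<\lambda_a$, with $\lambda_0<\Lambda$ if $\Lambda>0$. For $L$ large, all the hypotheses of Theorem \ref{thmC} hold, and so do those of Theorem \ref{thmB} if $\Lambda>0$. After doubling $\eps$, they continue to hold for all initial data which are sufficiently $C^{N_1}$-close to \eqref{data}.

For any such data, Theorem \ref{thmC} gives a point $x$ with $T(x)=\infty$ and $\Lambda_\infty(x)\geq V(0)$. The origin is the only critical point with $V\geq V(0)$. Hence $\Lambda_\infty(x)=V(0)$, and Theorem \ref{thmA}(iii) shows that $\phi\to0$ on the growing balls. If $\Lambda>0$, completeness follows from Theorem \ref{thmB}. On $\partial\B$ we then have $\Lambda_\infty\leq\Theta|_{t=0}<V(0)$, so $\Lambda_\infty=\Lambda$ there. This proves Theorem \ref{thmD}. \hfill$\blacksquare$

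\begin{remark}\label{rem:sharp}
The data \eqref{data} also exist when $\beta\eta^2\geq\frac43V(0)$, which by \eqref{nu} means that $\nu\geq H_*$. In normal coordinates $z$ about a zero $x$ of $\phi$, they depend smoothly on $1/L$. At $1/L=0$ they are the data of de Sitter space in its flat slicing, with $\phi=0$. The derivative of the solution $\phi$ with respect to $1/L$ solves the linearized Higgs equation, with data $(\ell,\nu\ell)$ for a non-zero linear map $\ell(z)$. It therefore equals $\e^{\nu t}\ell(z)$. Consequently, for each fixed $t$,
\[
L\,|\bar\D\phi|(t,x)\longrightarrow\e^{(\nu-H_*)t}|\d\ell|\qquad\text{as }L\to\infty.
\]
Since $\eps=C/L$, no estimate of the form in Theorem \ref{thmA}(i) can hold. Thus in \eqref{adm} the constant $\frac43$ cannot be increased, nor can the inequality be made non-strict.
\end{remark}

\appendix

\section{An Interpolation Inequality}

The following variant of Hamilton's inequalities \cite[\S12]{Ham82} has a constant which does not depend on the frame.

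\begin{lemma}\label{lem:interp}
Let $e_a$ be a frame and $\mu$ a smooth positive probability measure on a closed three-manifold. Let $b>0$, and suppose that $|\operatorname{div}_\mu e_a|\leq3b$ and $|Z|\leq b$. Then
\[
\|\eth^jZ\|_{L^{2N/j}}\leq C\,b^{1-j/N}\big(\|\eth^NZ\|_{L^2}+b^{N+1}\big)^{j/N},\qquad0\leq j\leq N,
\]
where $C$ depends only on $N$ and the number of components of $Z$.
\end{lemma}

\begin{proof}
Put $q_j=2N/j$ and $\alpha_j=b^{-j-1}\|\eth^jZ\|_{L^{q_j}}$, so that $\alpha_0\leq1$. Let $1\leq j<N$ and $q=q_j>2$, and let $u$ be a component of $\eth^{j-1}Z$. Integration by parts gives, for each fixed $a$,
\[
\int|e_au|^q\,\d\mu\leq(q-1)\int|u|\,|e_au|^{q-2}|e_ae_au|\,\d\mu+3b\int|u|\,|e_au|^{q-1}\,\d\mu.
\]
We have $1/q_{j-1}+1/q_{j+1}=2/q_j$ and $\|u\|_{L^{q_j}}\leq\|u\|_{L^{q_{j-1}}}$. H\"older's inequality therefore yields $\alpha_j^2\leq C\alpha_{j-1}(\alpha_{j+1}+\alpha_j)$.

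The numbers $\beta_j=1+\max_{i\leq j}\alpha_i$ thus satisfy $\beta_j^2\leq C\beta_{j-1}\beta_{j+1}$ and $\beta_0\leq2$. The sequence $\log\beta_j+\frac12j^2\log C$ is convex, and so $\beta_j\leq C\beta_N^{j/N}$. In particular
\[
\beta_N\leq\beta_{N-1}+\alpha_N\leq C\beta_N^{1-1/N}+\alpha_N,
\]
whence $\beta_N\leq C(1+\alpha_N)$. We conclude that $\alpha_j\leq C(1+\alpha_N)^{j/N}$, which is the claim.
\end{proof}

\begin{thebibliography}{SSTM96}
\small

\bibitem[BV94]{BV94} R. Basu and A. Vilenkin, \emph{Evolution of topological defects during inflation}, Phys. Rev. D 50 (1994), 7150.

\bibitem[CB09]{CB09} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.

\bibitem[CBG69]{CBG69} Y. Choquet-Bruhat and R. Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. 14 (1969), 329--335.

\bibitem[CV97]{CV97} I. Cho and A. Vilenkin, \emph{Spacetime structure of an inflating global monopole}, Phys. Rev. D 56 (1997), 7621.

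\bibitem[ERW97]{ERW97} F. B. Estabrook, R. S. Robinson and H. D. Wahlquist, \emph{Hyperbolic equations for vacuum gravity using special orthonormal frames}, Class. Quantum Grav. 14 (1997), 1237.

\bibitem[Fri86]{Fri86} H. Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. 107 (1986), 587--609.

\bibitem[Fri91]{Fri91} H. Friedrich, \emph{On the global existence and the asymptotic behavior of solutions to the Einstein--Maxwell--Yang--Mills equations}, J. Differential Geom. 34 (1991), 275--345.

\bibitem[FRS23]{FRS23} G. Fournodavlos, I. Rodnianski and J. Speck, \emph{Stable big bang formation for Einstein's equations: the complete sub-critical regime}, J. Amer. Math. Soc. 36 (2023), 827--916.

\bibitem[FS21]{FS21} G. Fournodavlos and J. Smulevici, \emph{The initial boundary value problem for the Einstein equations with totally geodesic timelike boundary}, Comm. Math. Phys. 385 (2021), 1615--1653.

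\bibitem[Ham82]{Ham82} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.

\bibitem[Lei26]{Lei26} M. Leimbacher, \emph{Stability of de Sitter space and expansion at the conformal boundary}, arXiv:2605.03481.

\bibitem[Lin94]{Lin94} A. Linde, \emph{Monopoles as big as a universe}, Phys. Lett. B 327 (1994), 208--213.

\bibitem[LOW22]{LOW22} C. Liu, T. A. Oliynyk and J. Wang, \emph{Future global existence and stability of de Sitter-like solutions to the Einstein--Yang--Mills equations in spacetime dimensions $n\geq4$}, preprint, 2022.

\bibitem[LS98]{LS98} W. Lohmiller and J.-J. E. Slotine, \emph{On contraction analysis for non-linear systems}, Automatica 34 (1998), 683--696.

\bibitem[Maj84]{Maj84} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem[NT25]{NT25} J.-P. Nicolas and G. Taujanskas, \emph{Global finite energy solutions of the Maxwell-scalar field system on the Einstein cylinder}, arXiv:2507.16750.

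\bibitem[Ren04]{Ren04} A. D. Rendall, \emph{Accelerated cosmological expansion due to a scalar field whose potential has a positive lower bound}, Class. Quantum Grav. 21 (2004), 2445--2454.

\bibitem[Rin08]{Rin08} H. Ringstr\"om, \emph{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. 173 (2008), 123--208.

\bibitem[Rin09]{Rin09} H. Ringstr\"om, \emph{Power law inflation}, Comm. Math. Phys. 290 (2009), 155--218.

\bibitem[SB90]{SB90} D. S. Salopek and J. R. Bond, \emph{Nonlinear evolution of long-wavelength metric fluctuations in inflationary models}, Phys. Rev. D 42 (1990), 3936.

\bibitem[SSTM96]{SSTM96} N. Sakai, H. Shinkai, T. Tachizawa and K. Maeda, \emph{Dynamics of topological defects and inflation}, Phys. Rev. D 53 (1996), 655.

\bibitem[Sve11]{Sve11} C. Svedberg, \emph{Future stability of the Einstein--Maxwell-scalar field system}, Ann. Henri Poincar\'e 12 (2011), 849--917.

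\bibitem[Tau19]{Tau19} G. Taujanskas, \emph{Conformal scattering of the Maxwell-scalar field system on de Sitter space}, J. Hyperbolic Differ. Equ. 16 (2019); arXiv:1809.01559.

\bibitem[Vil94]{Vil94} A. Vilenkin, \emph{Topological inflation}, Phys. Rev. Lett. 72 (1994), 3137.

\bibitem[Wal83]{Wal83} R. M. Wald, \emph{Asymptotic behavior of homogeneous cosmological models in the presence of a positive cosmological constant}, Phys. Rev. D 28 (1983), 2118.

\end{thebibliography}

\end{document}
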